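\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The exact tightness threshold for phase synchronization,\\ and tractability beyond it}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
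In phase synchronization one observes $C=zz^*+\sigma W$, where $z$ has unit-modulus entries and $W$ is complex Gaussian noise. Zhong and Boumal proved that a semidefinite relaxation (SDP) computes the maximum likelihood estimator (MLE) when $\sigma\le c\sqrt{n/\log n}$. We find the probability that the SDP is tight at every noise level: it is $\exp(-\kappa\sigma^2e^{-n/\sigma^2})+o(1)$, with $\kappa$ explicit. The threshold is therefore $\sqrt{n/\log n}$, with constant one. We then show that the MLE remains tractable well after the SDP has failed. For $\sigma\le\sqrt{n/((1+\varepsilon)\log\log n)}$, the likelihood has a single local maximum up to phase, and the MLE can be computed in polynomial time. As a by-product, we identify the law of the MLE in total variation. The main tool is a new inequality for the expected determinant of a Gaussian matrix on the event that it is positive definite.
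\end{abstract}

\section{Introduction}

Phase synchronization asks for a vector $z$ in $\C_1^n=\{x\in\C^n:|x_1|=\dots=|x_n|=1\}$, given noisy measurements of its relative phases:
\[
C=zz^*+\sigma W.
\]
The matrix $W$ is Hermitian with zero diagonal. Its entries above the diagonal are independent standard complex Gaussians, so $\E|W_{kl}|^2=1$. The MLE $\hat x$, defined up to a global phase, solves the nonconvex problem
\begin{equation}\tag{P}\label{P}
\max_{x\in\C_1^n}\ x^*Cx .
\end{equation}
The standard convex relaxation is
\begin{equation}\tag{SDP}\label{SDP}
\max_{X\succeq0}\ \tr(CX)\quad\text{subject to }\diag(X)=\1 .
\end{equation}
It is called \emph{tight} if it has a solution of rank one, which is then $\hat x\hat x^*$.

Bandeira, Boumal and Singer \cite{BBS} proved tightness for $\sigma\le cn^{1/4}$. Zhong and Boumal \cite{ZB} reached $\sigma\le c\sqrt{n/\log n}$, and showed that the generalized power method finds $\hat x$ in the same range. The best explicit condition we know is Zhang's, $\sigma\le\sqrt{n/(9\log n)}$ \cite{Zhang}. He also showed that for larger $\sigma$ the solutions of the two problems are exponentially close in $n/\sigma^2$. These works do not say when tightness fails. Our first result settles this for all $\sigma$.

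\begin{theorem}\label{t1}
Fix $\varepsilon\in(0,1)$. With high probability, \eqref{SDP} is tight if $\sigma\le(1-\varepsilon)\sqrt{n/\log n}$, and is not tight if $\sigma\ge(1+\varepsilon)\sqrt{n/\log n}$. If $n/\sigma^2=\log n-\log\log n+s$, the probability of tightness tends to $\exp(-\kappa e^{-s})$, where $\kappa\approx0.4659$.
\end{theorem}

So the relaxation does need the logarithm. Zhong and Boumal asked whether efficient computation of the MLE needs it too, and whether second-order optimality conditions are sufficient for \eqref{P}. Sufficiency was first shown for $\sigma$ up to a small power of $n$ \cite{Bou,LYS}. It follows for $\sigma\le c\sqrt{n/\log n}$ from the estimates of \cite{ZB} and McRae's complex version \cite{McR} of a criterion of Rakoto Endor and Waldspurger \cite{RW}; see also \cite{Ling}. These criteria presuppose a tight relaxation, so by Theorem~\ref{t1} they cannot pass $\sqrt{n/\log n}$. Our second result does.

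\begin{theorem}\label{t2}
Fix $\varepsilon>0$ and let $\sigma\le\sqrt{n/((1+\varepsilon)\log\log n)}$. With high probability, $\hat x$ is the only second-order critical point of \eqref{P} up to phase, and it can be computed to any accuracy in polynomial time.
\end{theorem}

Both theorems use that the noise is Gaussian, whereas \cite{ZB} allows sub-gaussian noise. Theorem~\ref{t1} is sharp. We expect the noise level in Theorem~\ref{t2} to be sharp for the landscape statement, but we do not prove a converse.

\subsection*{The difficulty: small local fields}

Put $\lambda=\sqrt n/\sigma$ and take $z=\1$. The cavity method of statistical physics \cite{JMR,FNPR} predicts that $\hat x_k$ is the phase of a local field $\mu+\zeta_k$, with $\mu\approx\lambda$ and $\zeta_k$ standard complex Gaussian. The contraction argument of \cite{ZB} needs all these fields to be large, because $a\mapsto a/|a|$ has local Lipschitz constant $1/|a|$. At the tightness threshold, the smallest field has order $1/\lambda$. At the end of the range of Theorem~\ref{t2}, it is $n^{-1/2+o(1)}$.

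\subsection*{Counting local maxima}

Instead of following an iteration, we show with the Kac--Rice formula that the expected number of local maxima is $1+o(1)$. This way of proving that a landscape is trivial comes from spherical spin glasses \cite{FL,BCNS}. It was extended to approximate critical points in \cite{HS}, and Kac--Rice bounds were applied to the TAP free energy of $\mathbb Z_2$ synchronization in \cite{FMM}.

For \eqref{P}, the Hessian is a Gaussian matrix plus a diagonal matrix with some very small entries. We need its expected determinant, on the event of definiteness, with relative error $o(1)$. The new ingredient is Lemma~\ref{det}, which bounds this quantity by a mixture of explicit products. The resulting count also gives the law of the local fields, from which we read off the tightness threshold. At very high noise we disprove tightness by a separate argument.

\section{Main results}

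Throughout, $K$ is an absolute constant that may change from line to line. Limits are as $n\to\infty$, uniformly over the stated range of $\sigma$, and ``with high probability'' means with probability $1-o(1)$. Norms are Euclidean or operator norms, and $\bar x$ is the entrywise conjugate.

\paragraph{The noise matrix}
Conjugation by $\diag(z)$ preserves the law of $W$, so we take $z=\1$. Adding a real diagonal matrix to $C$ only adds a constant to both objectives. We may therefore replace $C/(\sigma\sqrt n)$ by
\[
Y=\frac\lambda n\1\1^*+V,\qquad\lambda=\frac{\sqrt n}\sigma,
\]
where $V$ is a GUE matrix, with density proportional to $e^{-n\tr(V^2)/2}$. With high probability, $\|V\|\le3$.

\paragraph{The quotient space}
Let $f(x)=\frac12x^*Yx$, and let $\cM$ be $\C_1^n$ modulo global phase. This is a flat torus with local coordinates $xe^{iu}$ (entrywise), where $u\in T=\{u\in\R^n:\1^Tu=0\}$. Let $Q=I-\1\1^T/n$. Write $Y_x=\diag(\bar x)Y\diag(x)$, define $V_x$ likewise, and set
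\[
d(x)=\Re Y_x\1,\quad g(x)=\Im Y_x\1,\quad S(x)=\diag(d(x))-Y_x,\quad H(x)=\Re S(x).
\]
Then $f(xe^{iu})=f(x)+g(x)^Tu-\frac12u^TH(x)u+O(\|u\|^3)$. We regard $H$ as an operator on $T$. A point is \emph{second-order critical} if $g(x)=0$ and $H(x)\succeq0$. The diagonal of $Y$ does not affect $g$, $S$ or $H$.

\paragraph{SDP approach}
The following statement contains Theorem~\ref{t1}. Here $I_1$ is the modified Bessel function.

\begin{theorem}\label{sdp}
Let $\kappa=\sqrt e\,I_1(1)/2$. Uniformly over $\sigma>0$,
\[
\PP\big(\eqref{SDP}\text{ is tight}\big)=\exp\big(-\kappa\sigma^2e^{-n/\sigma^2}\big)+o(1).
\]
The same holds for the event that \eqref{SDP} has a unique solution and it has rank one.
\end{theorem}

\paragraph{Nonconvex approach}
Fix $\varepsilon>0$. Our condition on the noise is
\begin{equation}\label{A}
\lambda^2\ge(1+\varepsilon)\log\log n .
\end{equation}
Call $x$ \emph{nearly critical} if $\|g(x)\|\le n^{-8}$ and $H(x)\succeq-\frac12n^{-2}I$. We use a standard ascent method (compare \cite{BAC}), which repeats $x\leftarrow xe^{iu}$ with the following choice of $u$.
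\begin{itemize}
\item If $\|g(x)\|\le n^{-8}$ but $x$ is not nearly critical, take $u=v/(16n^3)$. Here $v\in T$ is a unit eigenvector for the least eigenvalue of $H(x)$, signed so that $g(x)^Tv\ge0$.
\item Otherwise take $u=g(x)/(4n)$.
\end{itemize}

\begin{theorem}\label{land}
Under \eqref{A}, with high probability $\hat x$ is the only second-order critical point in $\cM$. If also $\sigma\ge1$, then with high probability:
\begin{enumerate}
\item[(i)] $H\succeq\frac12n^{-2}I$ on the ball of radius $8n^{-9/2}$ around $\hat x$, and this ball contains every nearly critical point;
\item[(ii)] from every starting point and for every $\tau\in(0,1)$, the ascent method comes within distance $\tau$ of $\hat x$ in $O(n^{19}+n^3\log(1/\tau))$ iterations.
\end{enumerate}
\end{theorem}

The exponents are not optimized. For $\sigma<1$ the MLE is computed by the algorithm of \cite{ZB}, so Theorem~\ref{t2} follows.

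\paragraph{The law of the MLE}
Let $\zeta\in\C^n$ have independent standard complex Gaussian entries, and let $M(\mu)=\E\cos\arg(\mu+\zeta_1)$. As $\mu\to\infty$, elementary expansions give
\begin{equation}\label{exp}
M(\mu)=1-\frac{1+o(1)}{4\mu^2},\qquad M'(\mu)=O(\mu^{-3}),\qquad\E|\mu+\zeta_1|=\mu+\frac{1+o(1)}{4\mu}.
\end{equation}
For large $\lambda$, the equation $\mu=\lambda M(\mu)$ thus has a unique root $\mu_*\in[\lambda-1,\lambda]$, and $\mu_*=\lambda-(1+o(1))/(4\lambda)$. Define $r^\circ_k>0$ and $x^\circ\in\C_1^n$ by $r_k^\circ x_k^\circ=\mu_*+\zeta_k$.

\begin{theorem}\label{law}
Under \eqref{A}, the total variation distance between the laws of $\hat x$ and $x^\circ$ on $\cM$ tends to zero.
\end{theorem}

\section{Proof organization for the landscape}\label{s3}

\subsection*{The Kac--Rice formula}

Let $\xi'\sim N(0,1/(4n))$ be independent of $V$. For $x\in\C_1^n$ define
\[
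m=\frac1n\sum_kx_k,\qquad\ell_k=\lambda\Re(m\bar x_k),\qquad\xi(x)=\frac{x^*Vx}{2n}+\xi',\qquad r(x)=d(x)-\xi(x)\1 .
\]
The shift by $\xi$ makes the coordinates of $r$ independent. For a real symmetric matrix $A$, let $F(A)$ be the determinant of its compression to $T$ if that compression is positive definite, and let $F(A)=0$ otherwise. The function $F$ is nondecreasing in the semidefinite order.

\begin{lemma}\label{KR}
For fixed $x$, the variables $g(x)$, $r_1(x),\dots,r_n(x)$, $\xi(x)$ and $QV_xQ$ are independent. We have $r_k\sim N(\ell_k,1/2)$ and $\xi\sim N(0,1/(2n))$, and $V_x$ is a GUE matrix. The density of $g(x)$ at $0$ is
\[
p(x)=\pi^{-(n-1)/2}\exp\Big(-\lambda^2\sum_k(\Im m\bar x_k)^2\Big).
\]
When $g(x)=0$,
\begin{equation}\label{S}
S(x)=Q\Big(\diag(r)+\xi I-V_x-\frac\lambda n\bar x\bar x^*\Big)Q .
\end{equation}
For every measurable phase-invariant $\varphi(x,V,\xi')\ge0$,
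\begin{equation}\label{kr}
\E\sum_{x\in\cM:\ g(x)=0,\ H(x)\succeq0}\varphi=\int_\cM p(x)\,\E\big[F(H(x))\,\varphi\mid g(x)=0\big]\,dx .
\end{equation}
\end{lemma}

\subsection*{A determinant inequality}

For $y\ge0$ set
\[
\psi(a,y)=\tfrac12\big(a+\sqrt{a^2+y}\big),\qquad\Psi(r,y)=\frac1n\sum_{j=1}^n\prod_{k\ne j}\psi(r_k,y).
\]
If all $r_k$ are positive, then $\Psi(r,0)=F(\diag(r))$. The next lemma says that adding noise with operator norm of order one costs no more than smoothing the positive part at scale $n^{-1/2}$.

\begin{lemma}\label{det}
Let $Z=\xi I-G$, where $G$ is the real part of a GUE matrix and $\xi\sim N(0,1/(2n))$ is independent of $G$. Let $\cE$ be a standard exponential variable. For all $n\ge2$ and all $r\in\R^n$,
\[
\E F(\diag(r)+Z)\le\E\,\Psi\big(r,\,60(1+\cE)/n\big).
\]
\end{lemma}

To prove it, we show that $\E F(\diag(r)+\sqrt tZ)$ satisfies a closed differential inequality in $(t,r)$, and we exhibit a supersolution.

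\subsection*{The first moment}

Let $\Omega=\{\|V\|\le4,\ |\xi'|\le1\}$, so $\PP(\Omega)\to1$. Write $h_k=r_kx_k$ and $w=\frac1n\sum_kh_k$. The second-order test behind the next lemma goes back to \cite{BBV,Bou}.

\begin{lemma}\label{loc}
On $\Omega$, every second-order critical point satisfies $|\xi|\le3$ and $\min_kd_k\ge-4$. If $\lambda$ exceeds an absolute constant, then $(r,x)$ also belongs to
\[
\cR=\big\{|m|\ge1-K/\lambda,\ \ |w-\lambda m|\le7,\ \ \min_kr_k\ge-7\big\}.
\]
\end{lemma}

\begin{proposition}\label{main}
Assume \eqref{A}. For a Borel set $\cA\subset\R^n\times\cM$, let $N(\cA)$ be the number of second-order critical points $x$ with $(r(x),x)\in\cA$. Uniformly in $\cA$,
\[
\E[1_\Omega N(\cA)]\le\PP\big((r^\circ,x^\circ)\in\cA\big)+o(1).
\]
\end{proposition}

Take $\cA$ to be the whole space. Since $N(\cA)\ge1$ always, $N(\cA)=1$ with high probability. This is the first claim of Theorem~\ref{land}. Applying the proposition to a general $\cA$ and to its complement gives
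\begin{equation}\label{TV}
\sup_\cA\big|\PP\big((r(\hat x),\hat x)\in\cA\big)-\PP\big((r^\circ,x^\circ)\in\cA\big)\big|\to0,
\end{equation}
which contains Theorem~\ref{law}. The rest of Theorem~\ref{land} comes from a smoothed version of the count, given in the appendix.

\section{Proof organization for the relaxation}\label{s4}

We use the dual certificate of \cite[Lemmas 4.3 and 4.4]{BBS}. It states that $xx^*$ solves \eqref{SDP} if and only if $S(x)\succeq0$, and that the solution is unique if $S(x)$ also has rank $n-1$. Note that $S(x)\succeq0$ forces $g(x)=0$, because $\1^*S(x)\1=0$.

\subsection*{Low noise and the critical window}

Let $D=\diag(d(\hat x))$. The matrix $S(\hat x)$ is singular and unitarily equivalent to $D-V-\frac\lambda n\1\1^*$. By eigenvalue interlacing,
\begin{equation}\label{cert}
D-V\succ0\ \Longrightarrow\ S(\hat x)\succeq0\text{ with rank }n-1,\qquad D-V\not\succeq0\ \Longrightarrow\ S(\hat x)\not\succeq0 .
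\end{equation}
Near the threshold, a Schur complement shows that $D-V\succ0$ essentially when $\min_kd_k>1/\lambda$. Meanwhile \eqref{TV} gives $d_k\approx|\mu_*+\zeta_k|+1/(2\lambda)$. Tightness is thus decided by whether some local field falls in the disc of radius $1/(2\lambda)$.

\begin{lemma}\label{window}
Theorem~\ref{sdp} holds in the range $\lambda^2\ge\frac12\log n$.
\end{lemma}

\subsection*{High noise}

Proposition~\ref{main} does not cover small $\lambda$, so we argue differently. Let $\cV$ be the closure of $\{Qx'/\|Qx'\|:x'\in\C_1^n,\ Qx'\ne0\}$, and let
\[
\Gamma(x)=\min_{v\in\cV}v^*S(x)v .
\]
The set $\cV$ contains $iu$ for each unit vector $u\in T$, so $H(x)\succeq\Gamma(x)I$. If $g(x)=0$, then
\[
2f(x)-2f(xx')=x'^*S(x)x'\ge\Gamma(x)\|Qx'\|^2 .
\]
Hence \emph{at most one critical point has $\Gamma>0$}. Put $\eta=n^{-1/20}$.

\begin{lemma}\label{gap}
If $\lambda^2\le\frac12\log n$, then with high probability every $x$ with $S(x)\succeq0$ has $\Gamma(x)\ge\eta^2$.
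\end{lemma}

\begin{lemma}\label{nogap}
If $\lambda^2\le\frac12\log n$, then with high probability no critical point has $\Gamma(x)\ge\eta^2$.
\end{lemma}

The first lemma is a dimension count: $\cV$ has about $n$ real dimensions, while $Sv\approx0$ imposes about $2n$ conditions. The second compares Kac--Rice masses. Lowering the $d_k$ slightly increases the mass by a large factor, yet keeps $\Gamma>0$, where the total mass is at most one.

Together the lemmas show that tightness has probability $o(1)$ when $\lambda^2\le\frac12\log n$. In this range $\sigma^2e^{-n/\sigma^2}\ge2\sqrt n/\log n\to\infty$. With Lemma~\ref{window}, this proves Theorem~\ref{sdp}.

\section{Conclusions and perspectives}

The relaxation stops being tight at $n/\sigma^2=\log n-\log\log n+O(1)$. The nonconvex problem stays free of spurious local maxima at least down to $n/\sigma^2=(1+\varepsilon)\log\log n$.

The main open question is whether spurious local maxima appear once $n/\sigma^2\le(1-\varepsilon)\log\log n$. Here is a heuristic reason to expect so. In the physics literature, the ground state of a vector spin glass is stable as long as the mean inverse square of the local field stays below a constant; see \cite{FNPR}. In the plane this mean diverges logarithmically. Cut off at scale $n^{-1/2}$, it has order $\lambda^{-2}+e^{-\lambda^2}\log n$, which is the quantity that our proof needs to be small. We also leave open whether the generalized power method converges throughout \eqref{A}, and whether the results extend to non-Gaussian noise.

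\appendix
\section{Proofs}

\subsection*{Proofs for Section~\ref{s3}}

\begin{proof}[Proof of Lemma~\ref{KR}]
By unitary invariance, $V_x$ is a GUE matrix and $QV_xQ$ is independent of $V_x\1$. We have $Y_x\1=\lambda m\bar x+V_x\1$. The real and imaginary parts of $V_x\1$ are independent, with covariances $\frac12(I+\1\1^T/n)$ and $\frac12Q$. This gives $p(x)$.

Since $x^*Vx=\1^T(d-\ell)$, we find $\operatorname{Var}\xi=\operatorname{Cov}(d_k,\xi)=1/(2n)$. So $r$ has covariance $\frac12I$ and is independent of $\xi$. If $g(x)=0$ then $S\1=0$, so $S=QSQ$, which is \eqref{S}.

For fixed $x$, the map $V\mapsto g(x)$ is affine and onto $T$. So $\{(x,V):g(x)=0\}$ is a manifold of the same dimension as the space of matrices $V$. Its projection to $V$ is singular exactly where $\det H(x)=0$. By Sard's theorem, almost surely all critical points are nondegenerate. The area formula for this projection gives \eqref{kr}, which is the Kac--Rice formula \cite[Ch.~6]{AW}.
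\end{proof}

\begin{proof}[Proof of Lemma~\ref{det}]
Let $u(t,A)=\E F(A+\sqrt tZ)$ and $U(t,r)=u(t,\diag(r))$. The compression of $Z$ to $T$ has a nondegenerate Gaussian density. So $U$ is smooth for $t>0$. It is also continuous on $[0,1]\times\R^n$, with polynomial growth. Write $\partial_k=\partial/\partial r_k$.

\emph{Step 1: a differential inequality.} Fix $t>0$ and $A$. Let $\phi$ be the density of the compression of $A+\sqrt tZ$. The second derivative of $u$ in a direction $B$ is $\int_{X\succ0}\det X\;\partial_B^2\phi(X)\,dX$, where $X$ ranges over symmetric operators on $T$.

Take $B=bb^T$ with $b\in\R^n$, and integrate by parts twice. The first boundary term vanishes because $\det X=0$ on the boundary of the cone. The final interior term vanishes because $\det$ is affine in rank-one directions. Almost every boundary point $X$ has a one-dimensional kernel, spanned by a unit vector $v\in T$. There the inward unit normal is $vv^T$, and $\partial_B\det X=(b^Tv)^2\det'X$, where $\det'X>0$ is the product of the nonzero eigenvalues. Therefore
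\[
\partial^2_{bb^T}u=\int(b^Tv)^4\,\Lambda(dv)
\]
for a finite positive measure $\Lambda$ on unit vectors, which does not depend on $b$.

Now let $b\sim N(0,I_n)$. For symmetric $B$,
\[
\operatorname{Var}\tr(ZB)=\frac{2\tr B^2+(\tr B)^2}{2n}=\frac1{2n}\E(b^TBb)^2 .
\]
The heat equation thus reads $\partial_tu=\frac1{4n}\E_b\,\partial^2_{bb^T}u=\frac3{4n}\int d\Lambda$. Also $\partial_k^2U=\int v_k^4\,d\Lambda$. Minkowski's inequality in $L^2(\Lambda)$, applied to $1=\sum_kv_k^2$, gives
\begin{equation}\label{sub}
\partial_tU\le\frac3{4n}\Big(\sum_k\sqrt{\partial_k^2U}\Big)^2 .
\end{equation}

\emph{Step 2: a supersolution.} Let $y=60t(1+\cE)/n$ and $\widetilde U(t,r)=\E\Psi(r,y)$. Let $\langle\cdot\rangle$ be expectation under the law of $y$ reweighted by $\Psi(r,y)/\widetilde U$. Put $q_k=\sqrt{r_k^2+y}$, $\psi_k=\psi(r_k,y)$, and
\[
a_k=\frac{\partial_y\psi_k}{\psi_k}=\frac1{2q_k(r_k+q_k)},\qquad b_k=\frac{\partial_k^2\psi_k}{\psi_k}=\frac{2ya_k}{q_k^2},\qquad\omega_k=1-\frac{1/\psi_k}{\sum_j1/\psi_j}.
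\]
With $\alpha_k=\omega_ka_k$, we have $\partial_k^2\Psi=\omega_kb_k\Psi$ and $\partial_y\Psi=\Psi\sum_k\alpha_k$. Hence
\begin{equation}\label{ids}
\partial_k^2\widetilde U=\widetilde U\langle\omega_kb_k\rangle,\qquad\partial_t\widetilde U=\frac{\widetilde U}t\sum_k\langle y\alpha_k\rangle,\qquad\sum_k\langle\alpha_k\rangle\le\frac n{60t}.
\end{equation}
The last bound is integration by parts in $\cE$, with the nonpositive boundary term dropped.

We claim that $\langle b_k\rangle\le8\langle ya_k\rangle\langle a_k\rangle$. Note that $ya_k=\frac12(1-r_k/q_k)$.
\begin{itemize}
\item If $r_k\ge0$, then $ya_k$ is nondecreasing in $y$, while $q_k^{-2}$ is decreasing and at most $4a_k$. Chebyshev's correlation inequality gives $\langle b_k\rangle\le2\langle ya_k\rangle\langle q_k^{-2}\rangle$, and the claim follows.
\item If $r_k<0$, then $\frac12\le ya_k\le1$ and $q_k^{-2}\le2a_k$, which again gives the claim.
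\end{itemize}

Let $k_0$ minimize $r_k$. For $k\ne k_0$ we have $\frac12\le\omega_k\le1$, so $\langle\omega_kb_k\rangle\le32\langle y\alpha_k\rangle\langle\alpha_k\rangle$. By Cauchy--Schwarz and \eqref{ids},
\[
\Big(\sum_{k\ne k_0}\sqrt{\langle\omega_kb_k\rangle}\Big)^2\le\frac{32n}{60t}\sum_{k\ne k_0}\langle y\alpha_k\rangle .
\]
For $k=k_0$, the bounds $b_k\le2a_k$ and $y\ge60t/n$ give $\langle\omega_kb_k\rangle\le\frac{2n}{60t}\langle y\alpha_k\rangle$. One more use of Cauchy--Schwarz yields $(\sum_k\sqrt{\partial_k^2\widetilde U})^2\le\frac{34n}{60}\partial_t\widetilde U$. In particular,
\begin{equation}\label{super}
\frac3{2n}\Big(\sum_k\sqrt{\partial_k^2\widetilde U}\Big)^2\le\partial_t\widetilde U .
\end{equation}

\emph{Step 3: comparison.} The compression of $\diag(r)$ to $T$ has determinant $\frac1n\sum_j\prod_{k\ne j}r_k$. If it is positive definite, at most one $r_k$ is nonpositive, and the terms containing that factor are nonpositive. So $U(0,r)\le\widetilde U(0,r)$.

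Let $\Phi=\delta e^{2t}\sum_k\cosh r_k$ with $\delta>0$. Suppose that $U-\widetilde U-\Phi$ is positive somewhere on $[0,1]\times\R^n$. Then it attains its maximum at a point with $t>0$. At that point $\partial_tU\ge\partial_t\widetilde U+2\Phi$ and $\partial_k^2U\le\partial_k^2\widetilde U+\partial_k^2\Phi$. By \eqref{sub} and \eqref{super},
\[
\partial_tU\le\frac3{2n}\Big(\sum_k\sqrt{\partial_k^2\widetilde U}\Big)^2+\frac32\sum_k\partial_k^2\Phi\le\partial_t\widetilde U+\frac32\Phi,
\]
a contradiction. Let $\delta\to0$ and take $t=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{loc}]
The bound $|\xi|\le3$ is immediate. From $H_{kk}\ge0$ we get $d_k\ge Y_{kk}\ge-4$, so $r_k\ge-7$. At a critical point $h-\lambda m\1=Vx-\xi x$, so $|w-\lambda m|\le7$.

Rotate $x$ so that $m\ge0$. Write $x=c+is$ with $c,s$ real, and let $m_2=\frac1n\sum_kx_k^2$. Then
\[
0\le c^THc+s^THs=\sum_{k,l}\Re(Y_x)_{kl}\,(1-c_kc_l-s_ks_l)\le\lambda n\Big(m^2-\frac12-\frac{|m_2|^2}2\Big)+8n .
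\]
For $\lambda\ge32$ this gives $m\ge\frac12$. The equation $g=0$ says $\lambda ms=\Im V_x\1$, so $\|s\|^2\le64n/\lambda^2$. Hence $\Re m_2=1-2\|s\|^2/n\ge1-128/\lambda^2$. Inserting this in the display gives $m\ge1-K/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Write $x_k=e^{i\theta_k}$ and $y=60(1+\cE)/n$. By \eqref{S} and monotonicity, $F(H)\le F(\diag(r)+\xi I-\Re V_x)$. The product of $p(x)$ and the density of $r$ is $\pi^{1/2-n}e^{-\|h-\lambda m\1\|^2}$. Orbits of the global phase have length $2\pi\sqrt n$. Lemmas~\ref{KR}, \ref{det} and \ref{loc} therefore give
\begin{equation}\label{start}
\E[1_\Omega N(\cA)]\le\frac1{2\sqrt{\pi n}}\,\E_y\int_{\cA\cap\cR}e^{-\|h-\lambda m\1\|^2}\,\Psi(r,y)\,\frac{dr\,d\theta}{\pi^n},
\end{equation}
where $\theta$ ranges over $[0,2\pi)^n$.

\emph{Step 1: fixing the phase.} On $\cR$ we have $|w|=\lambda+O(1)$. Consider the arc of angles $\phi$ on which $w_\phi=we^{i\phi}$ satisfies $\Re w_\phi>0$ and $|\Im w_\phi|\le1$. Over this arc,
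\[
\int\Re w_\phi\;e^{-n(\Im w_\phi)^2}d\phi=\int_{-1}^1e^{-nv^2}dv=(1-o(1))\sqrt{\pi/n}.
\]
Insert this identity in \eqref{start}. The integrand in \eqref{start} is invariant under global phase, so we may set $\phi=0$ and multiply by $2\pi$. The constants cancel. On the remaining domain $\cR'=\cR\cap\{\Re w>0,\ |\Im w|\le1\}$, both $a=\Re w$ and $b=\lambda\Re m$ equal $\lambda+O(1)$. Since $\|h-\lambda m\1\|^2\ge\|Qh\|^2+n(a-b)^2$,
\[
\E[1_\Omega N(\cA)]\le(1+o(1))\,\E_y\int_{\cA\cap\cR'}e^{-\|Qh\|^2-n(\Im w)^2-n(a-b)^2}\,\lambda\Psi(r,y)\,\frac{dr\,d\theta}{\pi^n}.
\]

\emph{Step 2: reduction to product measures.} Let $\beta=\lambda^{-1/2}$ and $\mu_0=\beta a+(1-\beta)b$. For real $\mu$,
\[
(a-\mu)^2+\frac{(\mu-b)^2}\beta\le\frac{(a-\mu)^2}{1-\beta}+\frac{(\mu-b)^2}\beta=(a-b)^2+\frac{(\mu-\mu_0)^2}{\beta(1-\beta)}.
\]
Choose $K$ so that $L=[\lambda-K,\lambda+K]$ contains $[\mu_0-1,\mu_0+1]$ throughout $\cR'$. Then
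\[
e^{-n(a-b)^2}\le(1+o(1))\sqrt{\frac n{\pi\beta}}\int_Le^{-n(a-\mu)^2-n(\mu-b)^2/\beta}\,d\mu .
\]
Observe that $\|Qh\|^2+n(\Im w)^2+n(a-\mu)^2=\|h-\mu\1\|^2$.

Put $\Delta=\mu-\lambda M(\mu)$. On $L$, \eqref{exp} gives $|\Delta|\le K$ and $d\Delta/d\mu=1+o(1)$. The inequality $(\mu-b)^2\ge\Delta^2+2\Delta(\mu-b-\Delta)$ gives
\[
e^{-n(\mu-b)^2/\beta}\le e^{-n\Delta^2/\beta}\prod_k\chi(\theta_k),\qquad\chi(\theta)=\exp\big(2\lambda^{3/2}\Delta\,(\cos\theta-M(\mu))\big).
\]
Define the following measures for a single coordinate $(r,\theta)$:
\[
\nu_0=\pi^{-1}e^{-|re^{i\theta}-\mu|^2}1_{r\ge-7}\,dr\,d\theta,\qquad\gamma_\mu=r_+\nu_0,\qquad\nu=\psi(r,y)\chi\nu_0,\qquad\nu'=\lambda\chi\nu_0 .
\]
Thus $\gamma_\mu$ is the law of $\mu+\zeta_1$ in polar coordinates. Let $\Pi_{\mu,y}$ be the average over $j$ of the product measure with $\nu'$ in position $j$ and $\nu$ elsewhere. We have shown that
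\begin{equation}\label{mix}
\E[1_\Omega N(\cA)]\le(1+o(1))\sqrt{\frac n{\pi\beta}}\int_Le^{-n\Delta^2/\beta}\;\E_y\Pi_{\mu,y}(\cA)\,d\mu .
\end{equation}

\emph{Step 3: one-coordinate estimates.} For measures, $\|\cdot\|$ denotes total variation norm. Under $\gamma_\mu$ we have $1-\cos\theta\le2|\zeta_1|^2/\mu^2$. So $\log\chi$ has mean zero and is at most $K|\Delta|\lambda^{-1/2}(1+|\zeta_1|^2)$ in absolute value. Consequently
\[
1\le\int\chi\,d\gamma_\mu\le\int\chi^2d\gamma_\mu\le1+K\Delta^2/\lambda .
\]
By Cauchy--Schwarz, $\|(\chi\gamma_\mu)^{\otimes k}-\gamma_\mu^{\otimes k}\|^2\le e^{Kn\Delta^2}-1$ for $k\le n$.

Next, $0\le\psi(r,y)-r_+\le y/(2\sqrt{r^2+y})$, and $y\ge1/n$. On $|r|\le7$, the density of $\chi\nu_0$ is at most $e^{-\lambda^2+K\lambda^{3/2}}$. On $r\ge7$, Cauchy--Schwarz gives $\int r^{-2}\chi\,d\gamma_\mu\le K/\lambda^2$. Therefore
\[
\|\nu-\chi\gamma_\mu\|\le\epsilon_ny,\qquad\epsilon_n=K\big(\lambda^{-2}+e^{-\lambda^2+K\lambda^{3/2}}\log n\big).
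\]
Condition \eqref{A} gives $\epsilon_n\to0$. This is the only step that needs more than $\lambda\to\infty$. The same splitting gives
\[
\|\nu'-\gamma_\mu\|\le\int_{r\ge7}|\lambda\chi/r-1|\,d\gamma_\mu+K\lambda e^{-\lambda^2+K\lambda^{3/2}}=o(1).
\]
Finally, the usual bound for shifted Gaussians gives $\|\gamma_\mu^{\otimes n}-\gamma_{\mu_*}^{\otimes n}\|\le K\sqrt n|\mu-\mu_*|\le K\sqrt n|\Delta|$.

It follows that $\|\Pi_{\mu,y}\|\le K\exp(Kn\Delta^2+\epsilon_nny)$. It also follows that $\|\Pi_{\mu,y}-\gamma_{\mu_*}^{\otimes n}\|\to0$ whenever $n\Delta^2\to0$ and $ny$ stays bounded. In \eqref{mix}, substitute $v=\Delta\sqrt{n/\beta}$, so that $n\Delta^2=\beta v^2$ with $\beta\to0$, and recall that $ny=60(1+\cE)$. By dominated convergence in $(v,\cE)$, the right side of \eqref{mix} is at most $\gamma_{\mu_*}^{\otimes n}(\cA)+o(1)$, uniformly in $\cA$.
\end{proof}

\subsection*{Proofs for Section~\ref{s4}}

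\begin{proof}[Proof of Lemma~\ref{window}]
Condition \eqref{A} holds. So $\hat x$ is unique with high probability, and \eqref{TV} lets us compute with $(r^\circ,x^\circ)$ in place of $(r(\hat x),\hat x)$. We work on $\Omega$.

Suppose first that $\lambda^2\ge2\log n$, so that $\sigma^2e^{-n/\sigma^2}\to0$. Then $\PP(r_k^\circ\le\lambda/4)\le e^{-(\mu_*-\lambda/4)^2}\le n^{-1.1}$. With high probability all $d_k$ exceed $\lambda/4-3>\|V\|$, and \eqref{cert} gives the claim.

Now let $\frac12\log n\le\lambda^2\le2\log n$. Since $x^*Vx=\sum_kd_k-n\lambda|m|^2$, the definition of $\xi$ gives
\[
\xi=\frac1n\sum_kr_k-\lambda|m|^2+2\xi' .
\]
By Chebyshev's inequality and \eqref{exp}, with high probability
\[
\xi(\hat x)=\mu_*+\frac1{4\lambda}-\frac{\mu_*^2}\lambda+o(1/\lambda)=\frac{1+o(1)}{2\lambda}.
\]

Fix $\delta\in(0,1/10)$ and let $J=\{k:|d_k-\lambda|>\delta\lambda\}$. We have $\PP(|r_k^\circ-\lambda|>\delta\lambda-3)\le n^{-\delta^2/4}$ for large $n$. So $|J|\le n_0:=n^{1-\delta^2/5}$ with high probability.

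We recall two standard bounds, each valid with probability at least $1-2e^{-t^2}$ (see \cite{Ver}). The singular values of an $N\times k$ standard complex Gaussian matrix, $k\le N$, are within $K(\sqrt k+t)$ of $\sqrt N$. A $k\times k$ GUE matrix with entries of unit variance has norm at most $K(\sqrt k+t)$. Take $t^2=2n_0\log n$ and a union bound over all index sets of size at most $n_0$. With high probability, for some $c=c(\delta)>0$,
\[
\|V_{JJ}\|\le n^{-c},\qquad\|V_{JJ^c}V_{J^cJ}-I\|\le n^{-c}.
\]
The block $(D-V)_{J^cJ^c}$ has spectrum in $[(1-2\delta)\lambda,(1+2\delta)\lambda]$. Its Schur complement in $D-V$ therefore lies between $D_{JJ}-\frac{1+3\delta}\lambda I$ and $D_{JJ}-\frac{1-3\delta}\lambda I$.

By \eqref{cert}, outside an event of probability $o(1)$, the relaxation has a unique solution of rank one if $\min_kr_k>\frac{1+7\delta}{2\lambda}$, and it is not tight if $\min_kr_k<\frac{1-7\delta}{2\lambda}$.

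For fixed $b>0$, using $\mu_*^2=\lambda^2-\frac12+o(1)$,
\[
n\,\PP\Big(r_1^\circ\le\frac b{2\lambda}\Big)=(1+o(1))\frac{ne^{-\mu_*^2}}{4\pi\lambda^2}\int_{|v|\le b}e^{\Re v}\,d^2v=(1+o(1))\frac{\sqrt e}2\,bI_1(b)\,\sigma^2e^{-n/\sigma^2}.
\]
The $r_k^\circ$ are independent. Take $b=1\pm7\delta$, and let $\delta\to0$ after $n\to\infty$. The error is uniform, because $\sup_{\Theta\ge0}|e^{-\kappa'\Theta}-e^{-\kappa\Theta}|\to0$ as $\kappa'\to\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gap}]
We first show that $\cV$ has an $\eta$-net of size $\eta^{-(1+o(1))n}$. A vector $Qx'/\|Qx'\|$ has norm one, and its entries lie on a common circle in $\C$. Tile $\C$ by squares of side $\eta/(2\sqrt n)$. It suffices to count the ways of assigning squares to the entries.

At most $n/\log^2n$ entries exceed $(\log n)/\sqrt n$ in modulus. Their positions and squares can be chosen in $e^{O(n)}$ ways. The disc of radius $(\log n)/\sqrt n$ meets $O(\eta^{-2}\log^2n)=o(n)$ squares. The subset of these that the circle meets can be chosen in $2^{o(n)}$ ways. It has $O(\eta^{-1}\log n)$ elements, because a circle crosses each grid line at most twice. This proves the bound on the net.

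Now apply \eqref{kr} to count points with $S\succeq0$ and $\Gamma<\eta^2$, on the event $\|V\|\le4$. On this event $\tr H\le(\lambda+8)n$, so $F(H)\le(K\log n)^n$ by the AM--GM inequality. Also $p\le1$, and $\cM$ has volume at most $(2\pi)^n$. It is therefore enough to bound the probability of the event by $\eta^{(1-o(1))n}$, given $x$, $g(x)=0$ and $d$.

We may assume that $\|d\|\le(\lambda+4)\sqrt n$. Then $J=\{k:|d_k|\le\log^2n\}$ has $n-o(n)$ elements. The rows of $S$ indexed by $J$ form a matrix of norm at most $2\log^2n$. If $S\succeq0$ and $v^*Sv<\eta^2$, then Cauchy--Schwarz gives $\|(Sv)_J\|^2\le\|S_{JJ}\|\,\eta^2$. So some point $v'$ of the net has $\|(Sv')_J\|\le3\eta\log^2n$.

Fix $v'$. Project $Sv'$ onto the space of vectors supported on $J$ and orthogonal to $\1$ and $v'$. This space has complex dimension $n-o(n)$. By \eqref{S}, the projection is a constant plus $n^{-1/2}$ times a standard complex Gaussian vector. Bounding its density by the maximum shows that it has norm at most $3\eta\log^2n$ with probability at most $\eta^{(2-o(1))n}$. A union bound over the net completes the proof.
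\end{proof}

\begin{proof}[Proof of Lemma~\ref{nogap}]
In \eqref{kr}, condition on $x$, $\xi$ and $QV_xQ$, where $|\xi|\le3$. The $d_k$ are then independent $N(\ell_k+\xi,1/2)$ variables, and $S$ is a function of $d$ by \eqref{S}. Let $\varpi$ be the law of $d$ weighted by $F(H)$. Define
\[
\cD_0=\{d\in[-4,\infty)^n:\Gamma\ge\eta^2\},\qquad\cD_k=\cD_{k-1}-\tfrac12\eta^2e_k\quad(1\le k\le n).
\]
The function $\Gamma$ is nondecreasing in each $d_k$, and adding $c\1$ to $d$ adds $c$ to $\Gamma$. So each $\cD_k$ is a closed increasing set on which $\Gamma\ge\eta^2/2$.

A line in direction $e_k$ that meets $\cD_k$ does so in a half-line $\{d_k=b+s:s\ge0\}$, with $b\ge-5$. It meets $\cD_{k-1}$ in the part where $s\ge\eta^2/2$. At $s=0$ we have $H\succeq\frac12\eta^2I$, and increasing $s$ is a rank-one update of $H$. Hence the density of $\varpi$ on the half-line is proportional to
\[
(1+cs)\,e^{-(s-\alpha)^2},\qquad0\le c\le2/\eta^2,\qquad\alpha=\ell_k+\xi-b\le\lambda+8 .
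\]
The fraction of its mass in $[0,\eta^2/2]$ decreases with $\alpha$. Evaluating at $\alpha=\lambda+8$, this fraction is at least
\[
\frac{\eta^4e^{-(\lambda+8)^2}}{K(\lambda+8)}\ge n^{-3/4}
\]
for large $n$. Thus $\varpi(\cD_{k-1})\le(1-n^{-3/4})\varpi(\cD_k)$, and so $\varpi(\cD_0)\le e^{-n^{1/4}}\varpi(\cD_n)$.

Integrate this inequality over the conditioned variables, with weight $p(x)$. By Lemma~\ref{loc}, the integral of $\varpi(\cD_0)$ is at least the expected number of critical points with $\Gamma\ge\eta^2$ on $\Omega$. The integral of $\varpi(\cD_n)$ is at most the expected number of critical points with $\Gamma>0$, which is at most one.
\end{proof}

\subsection*{Proofs for Section 2}

Only parts (i) and (ii) of Theorem~\ref{land} remain.

\begin{proof}[Proof of Theorem~\ref{land}]
We work on the event $\|V\|\le3$. Since $\lambda\le\sqrt n$, the rows of $Y$ have $\ell_1$ norm at most $2n$. As $H(x)$ is the graph Laplacian of $\Re Y_x$,
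\begin{equation}\label{lip}
\|H(x)\|\le4n,\qquad\|H(xe^{iu})-H(x)\|\le8n\|u\| .
\end{equation}
Put $\delta=n^{-2}$, $s=n^{-7}$ and $\rho=4n^{-9/2}$. Let $\phi$ be the $N(0,s^2I)$ density on $T$, and define
\[
\cI=\int_\cM\phi(g(x))\,F(H(x)+\delta I)\,1_{\|g(x)\|\le1}\,dx .
\]

\emph{Step 1: $\E[\cI\,1_{\|V\|\le3}]\le1+o(1)$.} Fix $x$ and define $V^0$ by $V_x^0=V_x-\frac in(g\1^T-\1g^T)$. This is the orthogonal projection of $V$ onto the affine space $\{g(x)=0\}$. So $V^0$ is independent of $g(x)$ and has the law of $V$ given $g(x)=0$. It yields the same $H(x)$, and $\|V-V^0\|=\|g\|/\sqrt n$. Convolving Gaussian densities gives
\[
\E\phi(g(x))\le p(x)e^{2s^2\lambda^2n}=(1+o(1))p(x).
\]
Next replace $V^0$ by $V^1=V^0+\frac\delta nxx^*$. This translation preserves $g(x)=0$ and turns $H$ into $H+\delta I$. If $\|V\|\le3$ and $\|g\|\le1$, then $\|V^1\|\le4$, and the GUE densities at $V^0$ and $V^1$ differ by a factor of at most $e^{4n\delta}=1+o(1)$. Hence
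\[
\E[\cI\,1_{\|V\|\le3}]\le(1+o(1))\int_\cM p(x)\,\E\big[F(H)1_{\|V\|\le4}\mid g(x)=0\big]\,dx .
\]
The right side is at most $1+o(1)$, by \eqref{kr}, Proposition~\ref{main} and the independence of $\xi'$ and $V$.

\emph{Step 2: each nearly critical point contributes to $\cI$.} Let $x$ be nearly critical. Put $A=H(x)+\delta I\succeq\frac\delta2I$ and $B=H(x)A^{-1}$, so $\|B\|\le1$. Consider the points $xe^{iu}$ with $u=A^{-1}v$ and $\|v\|\le2s\sqrt n$. They lie within distance $\rho$ of $x$. By \eqref{lip}, at these points
\[
F(H+\delta I)\ge(1-64n^{-3/2})^n\det A,\qquad\|g+Bv\|\le n^{-8}+4n\rho^2=65n^{-8}.
\]
The second bound gives $\|g\|\le1$ and $\phi(g)\ge(1-o(1))\phi(Bv)$. Since $du=dv/\det A$, the ball of radius $\rho$ around $x$ contributes at least
\[
(1-o(1))\int_{\|v\|\le2s\sqrt n}\phi(Bv)\,dv\ge1-o(1)
\]
to $\cI$. If $H(x)$ has an eigenvalue in $[0,\delta]$, then $B$ has one in $[0,\frac12]$. Rescaling that direction shows that the contribution is then at least $2-o(1)$. These error terms are deterministic.

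\emph{Step 3: conclusion.} The point $\hat x$ is nearly critical, so $\cI\ge1-o(1)$. Moreover, $\cI\ge2-o(1)$ if $H(\hat x)\not\succeq\delta I$, or if some nearly critical point is farther than $2\rho$ from $\hat x$. By Step 1, these two events have probability $o(1)$. Outside them, \eqref{lip} gives $H\succeq(\delta-16n\rho)I\succeq\frac\delta2I$ within distance $2\rho$ of $\hat x$. This proves (i).

For (ii), suppose the current point is not nearly critical. By \eqref{lip} and Taylor's theorem, a gradient step raises $f$ by at least $n^{-17}/8$, and an eigenvector step raises it by at least $n^{-8}/1536$. Since $|f|\le n^{3/2}$, the method reaches a nearly critical point within $O(n^{19})$ iterations. That point lies in the ball of (i), where $\frac\delta2I\preceq H\preceq4nI$. From then on every step is a gradient step, and each one multiplies the distance to $\hat x$ by at most $1-n^{-3}/8$.
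\end{proof}

\end{document}
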